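\documentclass[12pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{corletter}[thmletter]{Corollary}
\newtheorem{question}{Question}

\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\out}{\operatorname{Out}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}

\title[Mapping class groups of homology spheres]{Every Farrell--Jones group of type VF is the mapping class group of a closed manifold}
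\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a group with a finite-index subgroup which has a finite classifying space and satisfies the Farrell--Jones conjecture. We construct a closed manifold whose group of orientation-preserving homeomorphisms modulo isotopy is isomorphic to $Q$. This applies to all virtually torsion-free hyperbolic and CAT(0) groups, to lattices in linear semisimple Lie groups, and to mapping class groups of surfaces. The manifolds are homology spheres with infinite fundamental group on which homotopic homeomorphisms are isotopic. The proof gives a method for killing the Hatcher--Wagoner classes in a mapping class group without creating new mapping classes.
\end{abstract}

\maketitle

\section{Introduction}

Many kinds of symmetry group are known to be arbitrary. Matumoto proved this for outer automorphism groups \cite{Ma}. Bumagin--Wise showed that finitely generated groups suffice to realise all countable groups in this way \cite{BW}, and Logan showed that the HNN-extensions of one triangle group suffice \cite{Lo}. The geometric model for an outer automorphism group is the \emph{mapping class group}
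\[
\Mod(M):=\pi_0\operatorname{Homeo}^+(M)
\]
of an oriented manifold $M$, and there are parallel results here. Kojima realised every finite group by a closed hyperbolic $3$-manifold \cite{Ko}, and Frigerio--Martelli realised every countable group by a hyperbolic $3$-manifold which is in general non-compact \cite{FM}.

This paper realises infinite groups by \emph{closed} manifolds. The two best understood classes of high-dimensional manifolds are both unsuitable. If $M$ is simply connected then its mapping class group is arithmetic, up to finite index and finite kernel \cite{Su}. If $M$ is aspherical then $\Mod(M)$ is typically much larger than $\out(\pi_1M)$. Indeed, on a torus or a closed hyperbolic manifold of large dimension the mapping classes which are homotopic to the identity form an infinite elementary abelian $2$-group \cite{Ha,FJ}. These classes come from the second Hatcher--Wagoner obstruction \cite{HW}, which has one generator for each non-trivial conjugacy class of $\pi_1M$. Hence controlling $\out(\pi_1M)$, as Belolipetsky--Lubotzky did for hyperbolic manifolds \cite{BeL}, does not control $\Mod(M)$.

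The main result of this paper is Theorem \ref{thm:A}, below. Its proof has two main ingredients. The first is a module over the fundamental group which has prescribed symmetries and whose interaction with the homotopy groups of spheres takes place only in degrees where it is harmless. The second is a handle argument showing that the same module kills every Hatcher--Wagoner class.

\p{Main theorems}
A group is of \emph{type F} if it has a finite classifying space, and of \emph{type VF} if a finite-index subgroup is of type F. A \emph{Farrell--Jones group} is a group which satisfies the $K$- and $L$-theoretic Farrell--Jones conjectures, with coefficients in additive categories and with finite wreath products \cite{Lu}.

\begin{thmletter}\label{thm:A}
For every Farrell--Jones group $Q$ of type VF there exists a closed, connected, smooth manifold $M$ such that $\Mod(M)\cong Q$. Moreover, $M$ is an integral homology sphere, every mapping class contains a diffeomorphism, and homotopic homeomorphisms of $M$ are isotopic.
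\end{thmletter}

Known cases of the Farrell--Jones conjecture \cite{BL,KLR,BB,Lu} give the following.

\begin{corletter}\label{cor:B}
Each of the following is the mapping class group of a closed manifold of dimension at least $56$:
\begin{enumerate}
\item every virtually torsion-free hyperbolic group;
\item every virtually torsion-free CAT(0) group, and so every finitely generated Coxeter group and right-angled Artin group;
\item every lattice in a connected, linear, semisimple Lie group;
\item every virtually polycyclic group;
\item every finite-index subgroup of the mapping class group of a closed orientable surface.
\end{enumerate}
\end{corletter}

The construction also realises groups with poor finiteness properties.

\begin{thmletter}\label{thm:C}
Let $J_1$ and $J_2$ be type F subgroups of a Farrell--Jones group of type F. Then the conclusions of Theorem \ref{thm:A} hold for $Q=J_1\cap J_2$.
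\end{thmletter}

The kernel of a homomorphism $J\to J'$ is the intersection of its graph with $J\times1$. Therefore Theorem \ref{thm:C} applies to the free group of countably infinite rank, and to every Bestvina--Brady group \cite{BeBr}.

We do not realise all finitely presented groups, and our manifolds are not aspherical. We return to both points in Section \ref{sec:Q}.

\p{Earlier methods}
Our embedding into an acyclic group follows the ideas of Baumslag--Dyer--Heller \cite{BDH}, with Leary's metric Kan--Thurston theorem \cite{Le} as input. The group $Q$ acts on $\pi_1M$ essentially by partial conjugations, as it does in Logan's construction \cite{Lo}. The idea that additional handles can turn a pseudo-isotopy into an isotopy goes back to Hatcher--Lawson \cite{HL}. However, a connected sum with a product of spheres creates many new mapping classes, and our task is to obtain the same effect while creating none.

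\p{Outline of the paper}
In Section \ref{sec:groups} we construct the acyclic groups which we need. In Section \ref{sec:main} we state Theorem \ref{thm:main}, the general form of the construction, and deduce Theorems \ref{thm:A} and \ref{thm:C}. In Section \ref{sec:module} we define a module $\Lambda$ and find its symmetries. In Section \ref{sec:complex} we realise $\Lambda$ by a finite complex $X$. In Section \ref{sec:manifold} we obtain $M$ by thickening $X$ and classify its homeomorphisms up to pseudo-isotopy. In Section \ref{sec:isotopy} we pass from pseudo-isotopy to isotopy, which proves Theorem \ref{thm:main}. Section \ref{sec:Q} contains questions.

\section{Acyclic groups}\label{sec:groups}

The main results of this section are Lemmas \ref{lem:envelope} and \ref{lem:star}. Together they embed a group of type F into an acyclic group which is normally generated by well-behaved subgroups. We write $\gamma_g$ for the automorphism $x\mapsto gxg^{-1}$.

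\p{Farrell--Jones groups}
We use the following facts; see \cite{Lu}.
\begin{enumerate}[(FJ1)]
\item Hyperbolic groups and CAT(0) groups are Farrell--Jones groups.
\item The class is closed under subgroups, finite-index overgroups, finite direct products, free products and directed unions.
\item Let $G\to\overline G$ be a homomorphism to a Farrell--Jones group. If the preimage of every cyclic subgroup is a Farrell--Jones group then so is $G$. By \cite{BKW}, this applies whenever the kernel is free.
\item If $G$ is a torsion-free Farrell--Jones group then $\Wh(G)=\Wh_2(G)=0$. If $G$ is also acyclic then $L_*(\Z)\to L_*(\Z G)$ is an isomorphism.
\end{enumerate}

\begin{lemma}\label{lem:FJ}
Let $G$ be the fundamental group of a finite tree of groups with vertex groups $K_v\times L_v$. Suppose that each edge group projects injectively to the adjacent groups $L_v$, and let $\overline G$ be the fundamental group of the resulting tree of groups with vertex groups $L_v$. If $\overline G$ is torsion-free, and $\overline G$ and all the $K_v$ are Farrell--Jones groups, then $G$ is a Farrell--Jones group.
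\end{lemma}

\begin{proof}
The kernel $K$ of $G\to\overline G$ is normally generated by the $K_v$. So it acts on the Bass--Serre tree $\mathcal T$ with trivial edge stabilisers, and $K\backslash\mathcal T$ is a tree. Let $J$ be the preimage of a cyclic subgroup $Z\leq\overline G$. By (FJ3) it is enough to treat $J$.

The edge stabilisers of $J$ inject into $Z$, and its vertex stabilisers have the form $K_v$ or $K_v\times\Z$. Exhaust $J\backslash\mathcal T$ by finite subgraphs and cut along the edges with trivial group. By (FJ2), it is enough to treat the fundamental group $J'$ of a finite connected subgraph which has at least one edge and has all edge groups infinite.

The group $K\cap J'$ acts cocompactly on the corresponding subtree, and the quotient embeds in $K\backslash\mathcal T$. Hence $K\cap J'=K_1\ast\cdots\ast K_r$, where each $K_i$ is conjugate to some $K_v$. The group $J'$ permutes the conjugacy classes of these factors. So the kernel of $K\cap J'\to\prod K_i$, which is free, is normal in $J'$, and the quotient has the form $(\prod K_i)\rtimes\Z$. Each $K_i$ is centralised by an element of $J'$ with non-trivial image in $Z$. Therefore a finite-index subgroup of $\Z$ acts by inner automorphisms, and the quotient is virtually $(\prod K_i)\times\Z$. Now apply (FJ2) and (FJ3).
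\end{proof}

\begin{lemma}\label{lem:envelope}
Every Farrell--Jones group $J$ of type F embeds in an acyclic Farrell--Jones group of type F.
\end{lemma}

\begin{proof}
Let $Y$ be a finite simplicial classifying space for $J$, and let $CY$ be its cone. Leary's theorem \cite{Le} gives a compact locally CAT(0) cube complex with the homology of $CY$, containing a locally convex subcomplex which maps to $Y$ by a homology isomorphism. On fundamental groups we obtain groups $T\leq U$ of type F, with $U$ acyclic, and a homology isomorphism $T\to J$. The diagonal map $T\to J\times U$ is an injective homology isomorphism. Hence $(J\times U)\ast_TU$ is of type F, and it is acyclic by the Mayer--Vietoris sequence. As $U\ast_TU$ is a torsion-free CAT(0) group, Lemma \ref{lem:FJ} applies.
\end{proof}

\p{Admissible groups}
Let $\cA$ be the class of one-ended, acyclic, hyperbolic groups of cohomological dimension two. Each $A\in\cA$ is a centreless duality group of dimension two. Therefore $A^d$ is an acyclic duality group of dimension $2d$. This means that
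\begin{equation}\label{eq:duality}
H^j(A^d;\Z[A^d]\otimes L)=0\quad\text{for all $j\neq2d$ and all abelian groups $L$,}
\end{equation}
and that $H^{2d}(A^d;\Z[A^d])$ is non-zero and torsion-free. For $d\geq2$ the group $A^d$ has a finite classifying space of dimension $2d$. See \cite[Chapter VIII]{Br}.

\begin{lemma}\label{lem:generate}
If $H_0$ is a finitely generated perfect group then there exist $A_1,\ldots,A_s\in\cA$, with $s\geq1$, such that $H_0\times A_1\times\cdots\times A_s$ is generated by finitely many subgroups belonging to $\cA$.
\end{lemma}

\begin{proof}
Choose generators $h_1,\ldots,h_r$ and write $h_i=w_i(h_1,\ldots,h_r)$, where $w_i$ is a product of commutators. Choose long words $c_1,\ldots,c_{r+2}$ in the commutator subgroup of $F(y,z)$ such that
\[
\langle x_1,\ldots,x_r,y,z;\ x_i^{-1}w_i(x_1,\ldots,x_r)c_i\ (1\leq i\leq r),\ yc_{r+1},\ zc_{r+2}\rangle
\]
is a $C'(1/6)$ presentation without proper powers. Its presentation complex is aspherical and acyclic, and the group is an infinite hyperbolic group which maps onto $H_0$. Its Grushko factors $A_j$ are acyclic, so they belong to $\cA$. The subgroups $A_j$ and the graphs of the maps $A_j\to H_0$ generate the product.
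\end{proof}

We call a group $G$ \emph{admissible} if it is an acyclic Farrell--Jones group of type F equipped with a non-empty finite family $\cC(G)$ of subgroups, each of the form $A^3$ for some $A\in\cA$, such that:
\begin{enumerate}[({A}1)]
\item the members of $\cC(G)$ normally generate $G$;
\item any two conjugates of members of $\cC(G)$ are equal or intersect trivially;
\item $N_G(C)/C$ is torsion-free for each $C\in\cC(G)$.
\end{enumerate}
The group $A^3$ is admissible, and a free product of finitely many admissible groups is admissible.

\begin{lemma}\label{lem:star}
Let $H\neq1$ be an acyclic Farrell--Jones group of type F. Let $\Gamma$ be the fundamental group of a finite star of groups with centre $H$, where each leaf has one of the following forms, with $A\in\cA$:
\begin{enumerate}[(a)]
\item $A^6$, whose diagonal is identified with a subgroup $A\leq H$;
\item $J\times A^3$, where $J$ is identified with a type F subgroup of $H$.
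\end{enumerate}
Suppose that the subgroups $A$ in (a) generate $H$. Then $\Gamma$ is admissible, where $\cC(\Gamma)$ consists of the factors $A^3\times1$ and $1\times A^3$ in (a) and the factors $A^3$ in (b). Each member of $\cC(\Gamma)$ has its leaf as its normaliser and meets all conjugates of $H$ trivially, and members in different leaves are not conjugate. The centre of $\Gamma$ is trivial.
\end{lemma}

\begin{proof}
Each edge group includes into its leaf by a homology isomorphism, so $\Gamma$ is acyclic. It is of type F, and Lemma \ref{lem:FJ} applies with $\overline G=H$. The members of $\cC(\Gamma)$ generate the leaves in (a), so they generate $H$ and hence $\Gamma$. Each member is normal in its leaf and meets the edge group trivially. So each of its non-trivial elements fixes exactly one vertex of the Bass--Serre tree. This gives (A2), (A3) and the statements about members. Finally, a central element lies in a leaf $A^6$ and so is trivial.
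\end{proof}

\section{The construction underlying Theorem \ref{thm:A}}\label{sec:main}

In this section we state Theorem \ref{thm:main} and deduce Theorems \ref{thm:A} and \ref{thm:C} from it.

\p{Markings}
A \emph{marking} of a group $\Gamma$ is a finite indexed family $\cI$ of embeddings $\iota:S_\iota\to\Gamma$ of admissible groups, such that $\Gamma$ is admissible with respect to the subgroups $\iota(C)$, where $\iota\in\cI$ and $C\in\cC(S_\iota)$. Several embeddings may have the same domain.

Fix an odd integer $m\geq21$ with $m>\operatorname{cd}\Gamma$, and fix $A\in\cA$. Put $B:=A^{(m+1)/2}$. Let $B^+$ be the group obtained from Lemma \ref{lem:star} by attaching a leaf of form (a) to each factor of $B$. Put
\[
D:=B^+\ast D_1\ast D_2\ast D_3\ast D_4,\qquad D_j:=A^3\ast A^3.
\]
Take a copy $D^\iota$ of $D$ for each $\iota\in\cI$, and let $G$ be the free product of $\Gamma$ and all the $D^\iota$. We extend each $\iota$ to an embedding $S_\iota\ast D\to G$ by identifying $D$ with $D^\iota$. Then $G$ is admissible with respect to the subgroups $\iota(C)$, where $C\in\cC(S_\iota\ast D)$.

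Let $\out(G;\cI)$ be the group of those classes $[\alpha]\in\out(G)$ such that for each $\iota\in\cI$ there exist $g\in G$ and $\iota'\in\cI$, with the same domain as $\iota$, satisfying $\alpha\circ\iota=\gamma_g\circ\iota'$ on $S_\iota\ast D$.

\begin{theorem}\label{thm:main}
There is a smooth homology sphere $M$ of dimension $n:=2m+14$ with $\pi_1M=G$ such that $\Mod(M)\to\out(G)$ is injective and has image $\out(G;\cI)$. Every mapping class contains a diffeomorphism.
\end{theorem}

Injectivity implies that homotopic homeomorphisms of $M$ are isotopic. So Theorems \ref{thm:A} and \ref{thm:C} reduce to finding markings with $\out(G;\cI)\cong Q$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $Q_0$ be a normal, finite-index subgroup of $Q$ of type F. Put $\Delta:=Q/Q_0$, write $\bar q$ for the image of $q$ in $\Delta$, and choose representatives $q_\delta$ for $\delta\in\Delta$, with $q_1=1$. By Lemmas \ref{lem:envelope} and \ref{lem:generate}, $Q_0$ embeds in a non-trivial acyclic Farrell--Jones group $H$ of type F which is generated by finitely many subgroups from $\cA$. The Krasner--Kaloujnine embedding gives $Q\leq H^\Delta\rtimes\Delta$, with $Q\cap H^\Delta=Q_0$.

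Form $\Gamma$ as in Lemma \ref{lem:star}, with centre $H^\Delta$. Attach a leaf of form (a) to each chosen generating subgroup in each coordinate, and attach one leaf $Q_0\times C_0$ of form (b). The group $\Delta$ acts on the star without this last leaf, permuting its leaves freely. So $Q\leq H^\Delta\rtimes\Delta$ acts on the fundamental group of this smaller star by conjugation. The action normalises $Q_0$, and we extend it to an action $q\mapsto\beta_q$ on $\Gamma$ which is trivial on $C_0$. Note that $\beta_q=\gamma_q$ for $q\in Q_0$.

Let $\cI$ consist of the maps $\iota_\delta:=\beta_{q_\delta}:\Gamma\to\Gamma$ and the inclusion $\iota_*:C_0\to\Gamma$. Write $D^\delta$ and $D^*$ for the corresponding copies of $D$. For $q\in Q$ let $\alpha_q$ be the automorphism of $G$ which is $\beta_q$ on $\Gamma$, is the identity on $D^*$, and satisfies
\[
\alpha_q\circ\iota_\delta=\gamma_c\circ\iota_{\bar q\delta},\qquad\text{where }c=q\,q_\delta\,q_{\bar q\delta}^{-1}\in Q_0.
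\]
This formula holds on $\Gamma$, and it defines $\alpha_q$ on $D^\delta$. One checks directly that $\alpha_{q'}\alpha_q=\alpha_{q'q}$, so we have a homomorphism $Q\to\out(G;\cI)$.

Suppose $\alpha_q$ is inner. It fixes $D^*$, whose centraliser is trivial, so $\alpha_q=1$. The displayed formula gives $\bar q=1$ and then $q=c=1$.

Now let $[\alpha]\in\out(G;\cI)$. After composing with some $\alpha_q$ and an inner automorphism we may assume $\alpha\circ\iota_1=\iota_1$, so $\alpha$ is the identity on $\Gamma$. Suppose $\alpha\circ\iota_\delta=\gamma_g\circ\iota_{\delta'}$. Comparing the actions on the conjugacy classes of members of $\cC(\Gamma)$ gives $\delta=\delta'$. Then $g$ centralises $\Gamma$, so $g=1$. Finally, $\alpha\circ\iota_*=\gamma_g\circ\iota_*$ for some $g$ centralising $C_0$, that is, for some $g\in Q_0$. Hence $\alpha=\gamma_g\circ\alpha_{g^{-1}}$, and so $\out(G;\cI)\cong Q$.
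\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Embed the ambient group in a group $H$ as above. Form $\Gamma$ with centre $H$, with leaves of form (a) as before, and with two leaves $J_1\times C_1$ and $J_2\times C_2$ of form (b). Let $\cI$ consist of the identity of $\Gamma$ and the inclusion of $\langle C_1,C_2\rangle=C_1\ast C_2$. Each class in $\out(G;\cI)$ has a unique representative which fixes $\Gamma$ and the first copy of $D$ pointwise. It conjugates the second copy by an element of the centraliser of $C_1\ast C_2$, and any such element can occur. This centraliser is $J_1\cap J_2$.
\end{proof}

The rest of the paper proves Theorem \ref{thm:main}.

\section{A rigid module}\label{sec:module}

In this section we construct a $\Z G$-module $\Lambda$ and a class $k\in H^{m+1}(G;\Lambda)$. Lemmas \ref{lem:rigid} and \ref{lem:k} say that the symmetries of this pair are exactly the elements of $\out(G;\cI)$.

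\p{The module}
Put $\nu_0:=n!$, $\nu_1:=\nu_0(\nu_0-1)$ and $\nu_2:=\nu_1(\nu_1-1)$. For $j=0,1,2$ put
\[
f_j(t):=1+\nu_j(t-1),\qquad\lambda_j:=1-1/\nu_j.
\]
Then $\Z[t^{\pm1}]/(f_j)\cong\Z[1/\nu_j(\nu_j-1)]$, with $t$ acting as $\lambda_j$. This is a $\Z[1/\nu_1]$-module in all three cases. The numbers $\lambda_j$ are multiplicatively independent, because a prime dividing $\nu_j-1$ does not occur in any earlier $\lambda_i$. Fix a prime $\ell$ which does not divide $\nu_2(\nu_2-1)$.

Let $t_j\in D_j=A^3\ast A^3$ be the product of a non-trivial element from each factor. For each domain $S$ of the marking choose distinct generators $g_0=1,g_1,\ldots,g_r$ of $S\ast D$ whose normal forms neither begin in $D_2$ nor end in $D_1$. (Use $1$, an element $b\in B\setminus\{1\}$, and elements of the form $byb$.) They lie in distinct double cosets $\langle t_2\rangle g\langle t_1\rangle$. We arrange that different domains have different values of $r$. We may assume that the members of $\cC(S\ast D)$ are pairwise non-conjugate. For a member $C$ put $t_C:=t_3$, unless $C\leq D_3$, in which case put $t_C:=t_4$.

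A superscript $\iota$ denotes the image under $\iota$. Let $V$ be the left $\Z G$-module with generators $u^\iota$, $v^\iota$, $w_C^\iota$, where $\iota\in\cI$ and $C\in\cC(S_\iota\ast D)$, and with relations
\begin{equation}\label{eq:relations}
f_1(t_1^\iota)u^\iota=0,\qquad f_2(t_2^\iota)v^\iota=\sum_{i=0}^r\ell^ig_i^\iota u^\iota,\qquad f_0(t_C^\iota)w_C^\iota=0.
\end{equation}
Let $\Lambda$ be the quotient of $V$ obtained by requiring that $\iota(C)$ fixes $w_C^\iota$.

The module $V$ is an extension of modules induced from the modules $\Z[t^{\pm1}]/(f_j)$. So it is a torsion-free $\Z[1/\nu_1]$-module, and $H_*(G;V)=0$ because $f_j(1)=1$.

The map $\Z G\to\Z[G/C]$ given by $x\mapsto xf_0(t_C)C$ is injective. Indeed, it is induced from the corresponding map for $H=C\ast\langle t_C\rangle$. That map sends $h$ to a combination, with non-zero coefficients, of the two ends $hC$ and $ht_CC$ of an edge in a tree, and every non-empty finite set of edges has a leaf. It follows that $\Lambda$ has projective dimension at most $6$, and that there are exact sequences
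\begin{equation}\label{eq:sequences}
0\to P\to V\to\Lambda\to0,\qquad0\to P\to E\to\Z\Omega\to0.
\end{equation}
Here $\Omega=\bigsqcup G/\iota(C)$, the module $E=\bigoplus\Z G$ is free, and $P$ is the sum of the modules induced from the augmentation ideals of the groups $\iota(C)$. These groups are acyclic, so
\[
H_*(G;P)=0\quad\text{and}\quad H_*(G;\Lambda)=0.
\]
Note also that $\Lambda[1/\nu_1]$ is torsion-free, as the summand generated by $w_C^\iota$ is induced from an action of $\iota(C\ast\langle t_C\rangle)$ on $\Z[1/\nu_1]$.

\p{Homological properties}
By a \emph{quadratic functor} we mean a functor $T$ from free abelian groups to abelian groups which has $T(0)=0$, has degree at most two, and commutes with directed unions of direct summands. For such a functor there is an abelian group $T'$ and a natural decomposition
\[
T(L_1\oplus L_2)=T(L_1)\oplus T(L_2)\oplus(L_1\otimes L_2\otimes T').
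\]

\begin{lemma}\label{lem:homology}
Let $W=P\otimes L$, where $L$ is an abelian group with trivial action.
\begin{enumerate}
\item For $C\in\cC(G)$ we have $H_i(C;W)=0$ if $i\geq1$, and $H^i(C;W)=0$ if $i\geq2$ and $i\neq6$.
\item If $\nu_1L=0$ then $\Tor_i^{G}(\Lambda,W)=0$ for $i\neq1$, and $\Ext^i_G(\Lambda,W)=0$ for $i\geq2$ with $i\neq6$.
\item If $T$ is a quadratic functor then $H_i(G;T(P))=0$ for $i\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (A2), each $C$-orbit in $\Omega$ is free or is a point. Tensor the second sequence in \eqref{eq:sequences} with $L$, and use \eqref{eq:duality} and the acyclicity of $C$.

(2) As $\nu_1$ is invertible on $V$ and kills $W$, all groups $\Tor^G_*(V,W)$ and $\Ext^*_G(V,W)$ vanish. Hence $\Tor_i^G(\Lambda,W)\cong\Tor_{i-1}^G(P,W)$. This is zero for $i=0$ and is $\bigoplus H_i(C;W)$ for $i\geq2$. Similarly, $\Ext^i_G(\Lambda,W)\cong\bigoplus H^i(C;W)$ for $i\geq2$. Now apply (1).

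(3) No element $g\in G$ interchanges two distinct points of $\Omega$. Otherwise $g^2\neq1$ fixes both, so by (A2) they have the same stabiliser; then $g$ normalises this stabiliser and lies in it by (A3), a contradiction. Thus the stabiliser of each point or unordered pair in $\Omega$ is acyclic and fixes it pointwise. The module $T(\Z\Omega)$ is a direct sum indexed by points and pairs, so by Shapiro's lemma it has no homology in positive degrees. The same holds for $T(E)$, and so for the kernel $K$ of the surjection $T(E)\to T(\Z\Omega)$. Since $E\to\Z\Omega$ splits over $\Z$, there is a natural exact sequence
\[
0\to T(P)\to K\to P\otimes\Z\Omega\otimes T'\to0.
\]
The last term has no homology in positive degrees, by (1) and Shapiro's lemma. The result follows.
\end{proof}

\p{Symmetries}
Write $\Lambda_\Q:=\Lambda\otimes\Q$, and let $U$ be the $\Q G$-submodule generated by the $u^\iota$. Both $U$ and $\Lambda_\Q/U$ are direct sums of cyclic modules, one for each generator. We call these the \emph{layers}. Each layer is induced from a character $\chi:H\to\Q^\times$, where $H=\langle t\rangle$ or $H=C\ast\langle t\rangle$ and $t$ is one of the \emph{letters} $t_i^\iota$. We have $\chi(H)=\langle\lambda_j\rangle$ for some $j$, which we call the \emph{weight} of the layer.

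The letters generate a malnormal family of cyclic subgroups, and no non-trivial power of a letter is conjugate into a member of $\cC(G)$. The support of an eigenvector of $g$ in a layer is a union of finite $\langle g\rangle$-orbits in $G/H$. With the normal form for free products, this gives two observations.
\begin{enumerate}[(E1)]
\item If $g\in G$ has a $\lambda_j$-eigenvector in a layer then the layer has weight $j$. If $j\in\{1,2\}$ then $g=xtx^{-1}$ for some $x\in G$, and the eigenvector is a multiple of the $x$-translate of the generator.
\item A letter $t'$ has an eigenvector in a layer only if $t'=t$, and then the eigenvector is a multiple of the generator.
\end{enumerate}
Further, for $t=t_2^\iota$ the space $U/f_2(t)U$ is a direct sum of lines, indexed by the pairs consisting of $\kappa\in\cI$ and a double coset $\langle t\rangle g\langle t_1^\kappa\rangle$. In this space
\begin{equation}\label{eq:lines}
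t^xg(t_1^\kappa)^yu^\kappa=\lambda_2^x\lambda_1^y\,gu^\kappa\neq0.
\end{equation}

\begin{lemma}\label{lem:rigid}
If $\alpha\in\operatorname{Aut}(G)$ and there is an $\alpha$-semilinear bijection $\varphi:\Lambda\to\Lambda$, then $[\alpha]\in\out(G;\cI)$.
\end{lemma}

\begin{proof}
We work in $\Lambda_\Q$. By (E1), $U$ is spanned by all $\lambda_1$-eigenvectors of elements of $G$, so $\varphi(U)=U$. Fix $\iota$. By (E1), after changing $\alpha$ by an inner automorphism and $\varphi$ accordingly, there exist $\iota',\iota''\in\cI$, $h\in G$ and $a,b\in\Q^\times$ such that
\begin{align*}
\alpha(t_1^\iota)&=t_1^{\iota'},&\varphi(u^\iota)&=au^{\iota'},\\
\alpha(t_2^\iota)&=ht_2^{\iota''}h^{-1},&\varphi(v^\iota)&\in bhv^{\iota''}+U.
\end{align*}
Applying $h^{-1}\varphi$ to the second relation in \eqref{eq:relations} gives
\[
a\sum_i\ell^ih^{-1}\alpha(g_i^\iota)u^{\iota'}=b\sum_i\ell^ig_i^{\iota''}u^{\iota''}\quad\text{in }U/f_2(t_2^{\iota''})U.
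\]
On each side the terms lie in distinct lines. Hence $\iota'=\iota''$ and the sums have the same length, so $\iota$ and $\iota'$ have the same domain. Moreover, there are a permutation $\sigma$ and integers $x_i$, $y_i$ with
\[
h^{-1}\alpha(g_i^\iota)=\iota'(t_2^{x_i}g_{\sigma(i)}t_1^{y_i}),\qquad a\,\ell^i\lambda_2^{x_i}\lambda_1^{y_i}=b\,\ell^{\sigma(i)}.
\]
Taking $\ell$-adic valuations shows that $\sigma(i)-i$ is constant, so $\sigma$ is the identity. By multiplicative independence, $x_i=x$ and $y_i=y$ do not depend on $i$. The case $i=0$ gives $h^{-1}=\iota'(t_2^xt_1^y)$. Therefore $\alpha(g_i^\iota)=\iota'(t_1^{-y}g_it_1^y)$ for all $i$, and the $g_i$ generate $S_\iota\ast D$.
\end{proof}

The module $\Lambda$ still has scalar automorphisms, and we remove these using a cohomology class. By the Mayer--Vietoris sequence and the choice of $m$, the group $G$ has cohomological dimension $m+1$, and for every module $W$ restriction gives
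\[
H^j(G;W)\cong\bigoplus_{\iota}H^j(B^\iota;W)\qquad(j\geq m).
\]
Choose a non-zero class $\omega\in H^{m+1}(B;\Z B)$. Define $k\in H^{m+1}(G;\Lambda)$ by requiring that its restriction to $B^\iota$ is the image of $\omega$ under the map $\Z B\to\Lambda$ with $1\mapsto u^\iota+\sum_Cw_C^\iota$.

\begin{lemma}\label{lem:k}
\leavevmode
\begin{enumerate}
\item $H^m(G;\Lambda)=0$.
\item The map $\End_G(\Lambda)\to H^{m+1}(G;\Lambda)$, $\varphi\mapsto\varphi_*k$, is injective.
\item If $[\alpha]\in\out(G;\cI)$ then there is an $\alpha$-semilinear bijection $\varphi$ of $\Lambda$ with $\varphi_*k=\alpha^*k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The module $\Lambda$ is an extension of modules induced from the subgroups $\langle t\rangle$ and $C\ast\langle t\rangle$. These meet all conjugates of $B^\iota$ trivially. So over $B^\iota$ the module $\Lambda$ is an extension of modules $\Z B\otimes L$, and \eqref{eq:duality} applies. In the same way $H^m(B^\iota;\Lambda_\Q/U)=0$, so $H^{m+1}(B^\iota;U)$ injects into $H^{m+1}(B^\iota;\Lambda_\Q)$.

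(2) We first work in $\Lambda_\Q$. By (E2), $\varphi(u^\iota)=a^\iota u^\iota$ for some $a^\iota\in\Q$. The vector $\varphi(v^\iota)-a^\iota v^\iota$ is killed by $f_2(t_2^\iota)$, so by (E2) it lies in $bv^\iota+U$ for some $b$. Equations \eqref{eq:relations} and \eqref{eq:lines} force $b=0$, and then the vector is zero by (E2). Next, $\varphi(w_C^\iota)$ is a combination of the $w_{C'}^\iota$ with $t_{C'}=t_C$, and it is fixed by $\iota(C)$. If $w_{C'}^\iota$ occurs then $C\leq C'\ast\langle t_C\rangle$, so $C=C'$ by the Kurosh theorem and (A2). Hence $\varphi(w_C^\iota)=a_C^\iota w_C^\iota$.

Suppose $\varphi_*k=0$. The orbit map from $\Q B^\iota$ to a layer, sending $1$ to its generator, is a split injection of $B^\iota$-modules, and $\omega$ has infinite order. Together with the last sentence of (1), this shows that all $a^\iota$ and $a_C^\iota$ vanish. So $\varphi$ takes values in the torsion subgroup of $\Lambda$. By \eqref{eq:sequences}, for each prime $e$ the $e$-torsion of $\Lambda$ embeds in the free $\mathbb F_eG$-module $E/eE$. As $f_j\not\equiv0\bmod e$, each $f_j(t)$ is injective on the torsion subgroup of $\Lambda$. The relations \eqref{eq:relations} now give $\varphi(u^\iota)=0$, then $\varphi(v^\iota)=0$, and $\varphi(w_C^\iota)=0$.

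(3) If $\alpha\circ\iota=\gamma_c\circ\iota'$, put $\varphi(gx^\iota):=\alpha(g)c\,x^{\iota'}$ for $x\in\{u,v,w_C\}$. This respects the relations. It matches the restrictions of $k$ to the groups $B^\iota$, since inner automorphisms act trivially on cohomology.
\end{proof}

\section{A rigid complex}\label{sec:complex}

In this section we realise the triple $(G,\Lambda,k)$ by a finite complex $X$. Proposition \ref{prop:E} finds its self-equivalences, and Proposition \ref{prop:dual} computes the obstruction groups needed for its thickening. We use the following stable stems \cite{To}:
\begin{equation}\label{eq:stems}
\pi_4^s=\pi_5^s=\pi_{12}^s=0,\qquad\pi_{13}^s=\Z/3\text{, generated by }\alpha_1\beta_1,
\end{equation}
where $\alpha_1\in\pi_3^s$ and $\beta_1\in\pi_{10}^s$. Note that $\nu_1$ kills $\pi_i^s$ for $1\leq i\leq13$.

\p{The complex}
Let $K$ be a finite classifying space for $G$ of dimension $m+1$ with one vertex. To its $m$-skeleton wedge an $m$-sphere for each generator of $\Lambda$. For each $w_C^\iota$ take a finite $6$-dimensional classifying space $BC$. Attach $BC\times S^m$ along $BC\vee S^m$, using a cellular map $BC\to K$ which induces $\iota$ and the sphere $w_C^\iota$. Attach an $(m+1)$-cell for each relation in \eqref{eq:relations}. Finally attach the $(m+1)$-cells of $K$, adding to each attaching map a combination of the new spheres which represents the value on that cell of a cocycle for $k$.

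The result is a finite complex $X$ of dimension $m+6$ with $\pi_1X=G$, and it maps to $K$. The kernel of $C_*(\widetilde X)\to C_*(\widetilde K)$ has homology $\Lambda$, concentrated in degree $m$; here we use the injectivity established before \eqref{eq:sequences}. So $\widetilde X$ is a Moore space for $\Lambda$ in degree $m$, and the first $k$-invariant of $X$ is $\pm k$. For every module $W$ we obtain long exact sequences
\begin{gather}
\cdots\to H^j(G;W)\to H^j(X;W)\to\Ext_G^{j-m}(\Lambda,W)\xrightarrow{\pm k}H^{j+1}(G;W)\to\cdots,\label{eq:coh}\\
\cdots\to\Tor^G_{j-m}(\Lambda,W)\to H_j(X;W)\to H_j(G;W)\to\cdots.\label{eq:hom}
\end{gather}
In particular, $X$ is acyclic.

\p{Homotopy groups}
For a free abelian group $L$ let $T_j(L)$ be the $j$th homotopy group of a wedge of $(m+1)$-spheres with homology $L$. By the Hilton--Milnor theorem, $T_j$ is a quadratic functor for $j\leq n$, and its cross terms are given by Whitehead products.

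\begin{lemma}\label{lem:pi}
We have $\pi_mX=\Lambda$ and $\pi_{m+1}X=0$. Let $m+2\leq j\leq n$.
\begin{enumerate}
\item There is a map from $\widetilde X$ to a wedge of $(m+1)$-spheres which induces $G$-isomorphisms $\pi_jX\cong T_j(P)$ for $j\notin\{2m-1,2m,2m+1\}$. In particular, $\pi_{m+1+s}X\cong P\otimes\pi_s^s$ for $1\leq s\leq13$.
\item If $j<n$ then $H_{n-j}(G;\pi_jX)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\widetilde X$ is a Moore space, $\pi_{m+1}X=\Lambda/2\Lambda=0$.

Let $\Sigma$ be a wedge of $(m+1)$-spheres with homology $P$. The space $\widetilde X$ has the homotopy type of an $(m+1)$-dimensional complex, so $[\widetilde X,\Sigma]=\Ext_\Z(\Lambda,P)$. Let $c$ be the map corresponding to the first sequence in \eqref{eq:sequences}. This class is $G$-invariant, so $c_*$ is $G$-equivariant. Since $V$ is uniquely $\nu_1$-divisible, $c$ is an isomorphism on homology modulo each prime dividing $\nu_1$. Hence the homotopy groups of its homotopy fibre are $\Z[1/\nu_1]$-modules, and may be computed after inverting $\nu_1$.

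This inverts all primes up to $n$. Also $n+1<3m-2$, and $\Lambda':=\Lambda[1/\nu_1]$ is torsion-free. So in degrees at most $n+1$ the localised homotopy groups of $\widetilde X$ are $\Lambda'$ in degree $m$ and a $G$-direct summand $\Lambda''$ of $\Lambda'\otimes\Lambda'$ in degree $2m-1$. Those of $\Sigma$ lie in degrees $m+1$ and $2m+1$. Up to degree $n$, the fibre therefore has homotopy only in degrees $m$, $2m-1$ and $2m$. This proves (1), and gives an exact sequence
\begin{multline*}
0\to\pi_{2m+1}X\to T_{2m+1}(P)\to T_{2m+1}(P)[1/\nu_1]\to\pi_{2m}X\\
\to T_{2m}(P)\to\Lambda''\to\pi_{2m-1}X\to T_{2m-1}(P)\to0.
\end{multline*}
The map $T_{2m}(P)\to\Lambda''$ is zero, as it goes from a torsion group to a torsion-free group. The kernel and cokernel of $T_{2m+1}\to T_{2m+1}[1/\nu_1]$ are quadratic functors. Hence each $\pi_jX$ is an extension of values at $P$ of quadratic functors, apart from the submodule $\Lambda''$ when $j=2m-1$. In that case $n-j=15$, and $H_{15}(G;\Lambda'\otimes\Lambda')=0$ because $\Lambda'$ is torsion-free and has flat dimension at most $6$. Now (2) follows from Lemma \ref{lem:homology}(3).
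\end{proof}

\begin{proposition}\label{prop:E}
The group of homotopy classes of self-equivalences of $X$ maps isomorphically onto $\out(G;\cI)$.
\end{proposition}

\begin{proof}
A self-equivalence acts semilinearly on $\pi_mX=\Lambda$, so by Lemma \ref{lem:rigid} the image lies in $\out(G;\cI)$.

We claim that $H^j(X;\pi_jX)=H^{j+1}(X;\pi_jX)=0$ for all $j>m$. We may assume $j=m+1+s$ with $1\leq s\leq5$. By \eqref{eq:coh} these groups embed in $\Ext_G^i(\Lambda,P\otimes\pi_s^s)$, where $i=s+1$ or $i=s+2$. By Lemma \ref{lem:homology}(2) this vanishes unless $i=6$. In that case $s\in\{4,5\}$, and the coefficients vanish by \eqref{eq:stems}.

Also $H^m(X;\Lambda)=0$, by \eqref{eq:coh} and Lemma \ref{lem:k}(1),(2). So by obstruction theory a self-map which induces an inner automorphism of $G$ is homotopic to the identity.

Given $[\alpha]\in\out(G;\cI)$, take $\varphi$ from Lemma \ref{lem:k}(3). As $(\alpha,\varphi)$ preserves the $k$-invariant, it is realised by a map from $X$ to its $m$th Postnikov stage. The obstructions to lifting this map to $X$ lie in the groups $H^{j+1}(X;\alpha^*\pi_jX)$ with $j>m$. These vanish by the claim, since $\alpha^*P\cong P$. The lift is an isomorphism on $\pi_1$ and on the homology of $\widetilde X$, so it is a homotopy equivalence.
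\end{proof}

\begin{proposition}\label{prop:dual}
We have $H_{n-j}(X;\pi_jX)=0$ for $2\leq j<n$. The group $H_0(X;\pi_nX)$ is generated by Whitehead products $[x,y]$ with $x\in\pi_{m+4}X$ and $y\in\pi_{m+11}X$.
\end{proposition}

\begin{proof}
As $\dim X=m+6$, we may assume $j\geq m+8$. By \eqref{eq:hom} and Lemma \ref{lem:pi}(2) it is enough to show that $\Tor^G_{n-j-m}(\Lambda,\pi_jX)=0$. Write $j=m+1+s$. The group is zero if $s>13$, and otherwise it is $\Tor^G_{13-s}(\Lambda,P\otimes\pi_s^s)$. By Lemma \ref{lem:homology}(2) this vanishes unless $s=12$, and $\pi_{12}^s=0$.

Now consider $\pi_nX=T_n(P)$. The quotient of $T_n$ by the image of its cross term is an additive functor, so its value at $P$ has the form $P\otimes L$. This has no coinvariants, as $H_0(G;P)=0$. So $H_0(G;T_n(P))$ is generated by elements $[a,b]\circ\theta$ with $a,b\in P$ and $\theta\in\pi_n(S^{2m+1})=\pi_{13}^s$. By \eqref{eq:stems} these are multiples of $[a,b]\circ\alpha_1\beta_1=\pm[a\circ\alpha_1,b\circ\beta_1]$. The classes $a\circ\alpha_1$ and $b\circ\beta_1$ come from $X$, by Lemma \ref{lem:pi}(1).
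\end{proof}

\section{Homeomorphisms up to pseudo-isotopy}\label{sec:manifold}

In this section we define $M$ and prove Theorem \ref{thm:main} with pseudo-isotopy in place of isotopy.

\p{The manifold}
Note that $n=2\dim X+2$. So there is a compact parallelisable smooth $n$-manifold $N_0\simeq X$ with one handle for each cell of $X$ \cite{Wa}. Put
\[
N:=N_0\times[0,1],\qquad M:=\partial N=N_0\cup N_1,
\]
where $N_1$ is a second copy of $N_0$. Turning the handles upside down shows that the inclusion $M\to N$ is $(m+8)$-connected and that $\partial N_1\to N_1$ is $(m+7)$-connected. Hence $\pi_1M=G$ and $\pi_2M=0$. As $N$ is acyclic, $M$ is a homology sphere.

We use the following observation twice. As $X$ is acyclic, every map from $X$ to a special orthogonal group is null-homotopic. So immersion theory and general position show that isotopy classes of orientation-preserving smooth embeddings $N_0\to M$, or $N\to\operatorname{int}N$, correspond bijectively to homotopy classes of maps.

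\begin{lemma}\label{lem:image}
The image of $\Mod(M)\to\out(G)$ is $\out(G;\cI)$, and each element of it is induced by an orientation-preserving diffeomorphism.
\end{lemma}

\begin{proof}
We have $\pi_mM=\Lambda$, so one inclusion follows from Lemma \ref{lem:rigid}. Conversely, an element of $\out(G;\cI)$ is induced by a self-equivalence of $N$, by Proposition \ref{prop:E}. This is homotopic to an orientation-preserving embedding $N\to\operatorname{int}N$. The complement is an $h$-cobordism, which is a product because $\Wh(G)=0$. So the embedding is isotopic to a diffeomorphism of $N$, which we restrict to $M$.
\end{proof}

\begin{proposition}\label{prop:pseudo}
If an orientation-preserving homeomorphism $f$ of $M$ is trivial in $\out(G)$ then $f$ is topologically pseudo-isotopic to the identity.
\end{proposition}

\begin{proof}
We first make $f$ the identity on $N_0$. As $N_0$ is acyclic, $[N_0,\mathrm{Top}/\mathrm O]$ is a point. By smoothing theory \cite{KS} and isotopy extension, we may therefore isotope $f$ to be a smooth embedding near $N_0$. By Proposition \ref{prop:E} and the connectivity of $M\to N$, the map $f|_{N_0}$ is homotopic to the inclusion. So it is isotopic to the inclusion, and we may assume that they are equal. Now $f$ restricts to a homeomorphism $f_1$ of $N_1$ which is the identity on $\partial N_1$, and so on $\pi_1N_1$.

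We next show that $f_1$ is homotopic to the identity relative to $\partial N_1$. The obstructions lie in the groups
\[
H^j(N_1,\partial N_1;\pi_jN_1)\cong H_{n-j}(X;\pi_jX).
\]
By Proposition \ref{prop:dual}, $f_1$ is homotopic to the identity modified on a disc by a sum of Whitehead products $[x,y]$, with $x\in\pi_{m+4}N_1$ and $y\in\pi_{m+11}N_1$. The elements of $\pi_nN_1$ whose modification does not change the relative homotopy class of the identity form a subgroup, so it is enough to treat one product. Represent $x$ by an embedding $S^{m+4}\times D^{m+10}\to N_1$. Relative homotopy classes of maps which agree with this embedding on the boundary correspond to elements of $\pi_{m+10}(\operatorname{Map}(S^{m+4},N_1),x)$. The evaluation fibration gives an exact sequence
\[
\pi_{m+11}N_1\to\pi_nN_1\to\pi_{m+10}(\operatorname{Map}(S^{m+4},N_1),x),
\]
in which the second map is modification on a disc and the first is $y\mapsto\pm[x,y]$ \cite{Wh}. So modification by $[x,y]$ has no effect.

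The resulting homotopy defines an element of the topological structure set of $N_1\times[0,1]$ relative to its boundary. As $N_1$ is acyclic, $(N_1\times D^i)/\partial$ is homotopy equivalent to $S^{n+i}$. So the relative normal invariants of $N_1\times D^i$ are supported in a disc and form the group $L_{n+i}(\Z)$. By (FJ4), the surgery obstruction map to $L_{n+i}(\Z G)$ is an isomorphism. Taking $i=1,2$ in the surgery exact sequence, we see that the structure set is a point. Hence the homotopy can be deformed, relative to the boundary, to a pseudo-isotopy. Extend it by the identity over $N_0$.
\end{proof}

\section{From pseudo-isotopy to isotopy}\label{sec:isotopy}

In this section we prove Proposition \ref{prop:isotopy}, which completes the proof of Theorem \ref{thm:main}. This is where we use the generators $w_C^\iota$ and condition (A1). Put $p:=m+1$, so $2p+3\leq n$. Let $\mathcal P(M)$ be the group of smooth pseudo-isotopies of $M$, and let
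\[
\tau:\pi_0\mathcal P(M)\to\pi_0\operatorname{Diff}(M)
\]
be restriction to $M\times\{1\}$.

\p{The Hatcher--Wagoner classes}
Attach a trivial $p$-handle to $M\times[0,1]$ along $M\times\{1\}$. Call the result $Y$, and its upper boundary $M'$. Since $\pi_2M=0$, composition with the Hopf map $\eta$ gives an isomorphism $\pi_{p+1}(Y,M)\cong\mathbb F_2G$.

Let $(a_z)_{z\in S^1}$ be a loop of framed, based embeddings $S^p\to M'$, starting at an embedding which meets the belt sphere transversely in one point. Attaching a $(p+1)$-handle along each $a_z$ gives a bundle over $S^1$ with fibre $M\times[0,1]$, trivialised along $M\times\{0\}$. Its monodromy is an element of $\pi_0\mathcal P(M)$. The loop also determines an element of $\pi_{p+1}M'$, and we call the image of this element in $\mathbb F_2G$ the \emph{invariant} of the loop. By the Pontryagin--Thom construction, the invariant counts the framed circles in which the moving sphere meets the belt sphere.

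We use the following form of the theorem of Hatcher--Wagoner \cite{HW}; see also \cite[Section 3]{Ha} and Igusa's correction \cite{Ig}. It requires only that $\pi_2M=0$ and that the dimension is large.

\begin{theorem}[Hatcher--Wagoner, Igusa]\label{thm:HW}
There is a homomorphism $\rho:\mathbb F_2G\to\pi_0\mathcal P(M)$ such that a loop with invariant $\mu$ has monodromy $\rho(\mu)$. It vanishes on the identity element of $G$ and takes equal values on conjugate elements. Its image is the kernel of a homomorphism $\pi_0\mathcal P(M)\to\Wh_2(G)$.
\end{theorem}

By (FJ4), $\rho$ is onto. The next lemma finds elements in the kernel of $\tau\rho$.

\begin{lemma}\label{lem:kill}
Let $e$ be one of the $p$-cells attached for the relations \eqref{eq:relations}. Write $X=X'\cup e$, and let $\theta\in\pi_{p-1}X'$ be the attaching class. If $\mu\in\Z G$ satisfies $(\mu\theta)\circ\eta=0$ in $\pi_pX'$, then $\tau\rho(\mu)=1$.
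\end{lemma}

\begin{proof}
No cell is attached over $e$, so $N=N'\cup h$, where $N'\simeq X'$ and $h$ is a $p$-handle. Attach a second $p$-handle $h'$ to $N'$ along a parallel copy of the framed attaching sphere of $h$. Then $h'$ is a trivial handle on $N'\cup h$, and $h$ is a trivial handle on $N'\cup h'\cong N$. Put $M':=\partial(N'\cup h\cup h')$. Parallel copies of the two cores, joined by an annulus, form a framed $p$-sphere $a$ in $M'$ which meets each of the two belt spheres transversely in one point.

By hypothesis, the element $\mu\in\mathbb F_2G=\pi_{p+1}(N'\cup h',N')$ has trivial boundary. So it lifts to $\pi_{p+1}(N'\cup h')$. Let $\xi$ be the image of this lift in $\pi_{p+1}(N'\cup h\cup h')\cong\pi_{p+1}M'$. By general position, $\xi$ is represented by a loop $(a_z)$ of based embeddings starting at $a$. As $M'$ is stably parallelisable and the codimension exceeds $p+1$, the framing of $a$ extends over the loop.

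Attach a $(p+1)$-handle to $N'\cup h\cup h'$ along each $a_z$. This gives a bundle $\mathcal N\to S^1$ of compact manifolds. We describe it in two ways.

Firstly, $\mathcal N$ is the product $(N'\cup h)\times S^1$ with a bundle of $h$-cobordisms attached, built from $h'$ and the $(p+1)$-handle. The loop has invariant $\mu$ with respect to $h'$. So the boundary bundle of $\mathcal N$ has monodromy $\tau\rho(\mu)$.

Secondly, $\mathcal N$ is the product $(N'\cup h')\times S^1$ with a bundle of $h$-cobordisms attached, built from $h$ and the $(p+1)$-handle. As $\xi$ comes from $N'\cup h'$, the loop has invariant $0$ with respect to $h$. So the boundary bundle of $\mathcal N$ is trivial.

Hence $\tau\rho(\mu)$ is conjugate to the identity.
\end{proof}

\begin{proposition}\label{prop:isotopy}
A homeomorphism of $M$ which is topologically pseudo-isotopic to the identity is isotopic to the identity.
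\end{proposition}

\begin{proof}
By the theorem that concordance implies isotopy for smooth structures \cite[Essay I]{KS}, every topological pseudo-isotopy of $M$ is isotopic to a smooth one. So it is enough to prove that $\tau\rho$ is trivial.

Let $e$ be the cell with attaching class $\theta=f_0(t_C^\iota)w_C^\iota$. Take $g\in G$ and $c\in\iota(C)$, and put $\mu:=g(c-1)$. The element $c$ fixes $w_C^\iota\in\pi_mX'$, because $X'$ contains the image of $BC\times S^m$. Also $f_0\equiv1\bmod2$. So $\mu\theta$ is divisible by $2$, and $(\mu\theta)\circ\eta=0$. By Lemma \ref{lem:kill},
\[
\tau\rho(gc)=\tau\rho(g).
\]
As $\rho$ is invariant under conjugation, this holds for all $g\in G$ and all $c$ in any conjugate of a member of $\cC(G)$. By (A1) these elements $c$ generate $G$. Therefore $\tau\rho(g)=\tau\rho(1)=1$ for all $g\in G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
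The map $\Mod(M)\to\out(G)$ is injective by Propositions \ref{prop:pseudo} and \ref{prop:isotopy}. The remaining statements follow from Lemma \ref{lem:image}.
\end{proof}

\section{Questions}\label{sec:Q}

We end with three questions which the construction leaves open.

\p{Finitely presented groups}
We need $Q_0$ to lie in a group with a finite classifying space, since otherwise we lose control of the higher homotopy groups of $X$.

\begin{question}
Is every finitely presented group the mapping class group of a closed manifold?
\end{question}

\p{Dimension}
The dimension of $M$ grows with the virtual cohomological dimension of $Q$.

\begin{question}
Is there a single dimension in which all the groups of Theorem \ref{thm:A} occur?
\end{question}

\p{Aspherical manifolds}
The higher homotopy of $M$ both removes unwanted automorphisms of $\pi_1M$ and kills the Hatcher--Wagoner classes. For aspherical manifolds it is therefore more natural to ask about outer automorphisms.

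\begin{question}
Which groups are isomorphic to $\out(\pi_1M)$ for a closed aspherical manifold $M$? Does every torsion-free hyperbolic group occur?
\end{question}

\end{document}
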